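\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb, amsmath, enumerate}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\Cp}{\mathbf{C}_p}
\newcommand{\Qpn}{\QQ_{p,n}}
\newcommand{\Qpi}{\QQ_{p,\infty}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\DdR}{\mathbf{D}_{\mathrm{dR}}}
\newcommand{\DK}{\mathbf{D}_{\mathrm{cris},K}}
\newcommand{\Drig}{\mathbf{D}^{\dagger}_{\mathrm{rig}}}
\newcommand{\Ddag}{\mathbf{D}^{\dagger}}
\newcommand{\BK}{\mathbf{B}^{\dagger}_{\mathrm{rig},K}}
\newcommand{\HIw}{H^1_{\mathrm{Iw}}}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Mel}{Mel}

\newtheorem{theorem}{Theorem}[subsection]
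\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Multivalued $p$-adic $L$-functions of infinite slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach to every newform of weight $k \ge 2$ which is supercuspidal at $p$ a $p$-adic $L$-function of order $(k-1)/2$, uniquely determined by critical $L$-values. It is an analytic function on a finite \'etale cover of the boundary of weight space. In its interpolation formula the local Weil group representation takes the place of the $U_p$-eigenvalue, and its monodromy group is the commutator subgroup of the image of this representation. We obtain it by extending the Perrin-Riou regulator, near the boundary of weight space, to all de Rham representations of $G_{\Qp}$. This gives the analytic continuation of the functions which Rodrigues Jacinto defined on a union of small discs.
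\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Aims}

The purpose of this paper is to construct cyclotomic $p$-adic $L$-functions for modular forms which are supercuspidal at $p$. Let $f$ be a newform of weight $k \ge 2$, and let $\cW$ be the rigid space of characters of $\Zp^\times$. If the Hecke polynomial of $f$ at $p$ has a root $\alpha_p$ of valuation $h < k-1$, there is a unique analytic function of order $h$ on $\cW$ interpolating the critical values of the twists of $f$ \cite{AV, Vis, MTT}. Kato \cite{Kato} showed that it is the image of an Euler system under the regulator of Perrin-Riou \cite{PR}. If $f$ is supercuspidal at $p$, neither construction applies: every twist of $f$ has infinite slope, and the Galois representation does not become semistable over any abelian extension of $\Qp$. This already happens for elliptic curves with additive reduction; see \cite{FL} for a recent discussion of the difficulty.

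Our main result (Theorem \ref{thm:main}) is that a $p$-adic $L$-function with the usual properties exists near the boundary of $\cW$, provided that it is allowed to be multivalued. Let $(\rho, D)$ be the two-dimensional representation of the Weil group $W_{\Qp}$ attached to $f$ by $p$-adic Hodge theory, and let $\omega \in D$ span the Hodge line. We construct a $D$-valued analytic function $L_p(f)$, of order $(k-1)/2$, on a finite \'etale cover of the boundary annuli of $\cW$. Let $\chi$ be the cyclotomic character and $\eta$ a character of large conductor $p^n$. The points of the cover above $\eta\chi^j$ are labelled by elements $g \in W_{\Qp}$ of degree $n$, and for $0 \le j \le k-2$ we have
\[
 L_p(f)(\eta\chi^j, g) = \frac{j!\, p^{n(j+1)}}{\tau(\eta^{-1})} \cdot \frac{L(f, \eta^{-1}, j+1)}{(2\pi i)^{j+1}\,\Omega^{\pm}} \cdot \rho(g)^{-1}\omega .
\]
This is the classical formula with $\rho(g)^{-1}$ in place of $\alpha_p^{-n}$, and together with the growth condition it determines $L_p(f)$. There are no restrictions on $p$ or on the level. The function is genuinely multivalued: its monodromy group is the commutator subgroup of $\rho(W_{\Qp})$ (Theorem \ref{thm:monodromy}).

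We deduce this from a local result. For every de Rham representation $V$ of $G_{\Qp}$ with non-negative Hodge--Tate weights, we define a regulator map from $\HIw(\Qp, V)$ to the sections of an explicit bundle with connection near the boundary of $\cW$, and we determine its image and its determinant (Theorems \ref{thm:regulator} and \ref{thm:image}). The new ingredient is a computation of the Mellin transform of Berger's differential equation $N$. We show that $N^{\psi = 0}$, viewed as a sheaf on weight space, is canonically the pullback of $N$ itself along a coordinate of $\cW$.

The closest earlier work is that of Rodrigues Jacinto \cite{RJ}. The exponential and logarithm maps of Perrin-Riou had been generalized to de Rham representations in \cite{Col98, CC99, Nak}, but not as maps to or from spaces of functions on $\cW$. Using $N$, Rodrigues Jacinto showed that the dual exponentials of an Iwasawa cohomology class are interpolated by an analytic function on a disc around each character of large conductor, and he applied this to Kato's class. Each of these discs contains only finitely many critical points. We show that his functions on the different discs are, up to explicit constant matrices, branches of a single function on a cover of each whole boundary annulus; this is what makes the uniqueness theorem possible. For supercuspidal forms we also show that they have no single-valued continuation (Corollary \ref{cor:nogo}). As in \cite{RJ}, we do not interpolate at characters of small conductor.

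\subsection{Outline of the paper}

Section \ref{sect:prelim} collects the results on $(\vp,\Gamma)$-modules that we use. In section \ref{sect:mellin} we construct the Mellin transform. It is given by a differential operator of infinite order, whose convergence follows by comparing the radius of convergence of the solutions of $N$ with an estimate for Mahler coefficients. That estimate is proved in appendix \ref{app:mahler}.

In section \ref{sect:evaluation} we evaluate the Mellin transform at locally algebraic characters. Section \ref{sect:regulator} defines the regulator and rewrites it as a function on a cover of weight space, and section \ref{sect:forms} applies it to Kato's Euler system.

\section{Preliminaries}
\label{sect:prelim}

\subsection{Notation}

Let $p$ be any prime. Put $\nu = 1$ if $p$ is odd and $\nu = 2$ if $p = 2$. Let $v$ be the valuation of $\Cp$ with $v(p) = 1$, let $|\cdot| = p^{-v}$, and let $E \subset \Cp$ be a finite extension of $\Qp$. We fix a compatible system $(\zeta_n)$ of primitive $p^n$-th roots of unity, which gives a basis $e_j$ of $\Qp(j)$, and we put $\Qpn = \Qp(\zeta_n)$.

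We identify $\Gamma = \Gal(\Qpi/\Qp)$ with $\Zp^\times$ by means of $\chi$, whose Hodge--Tate weight is taken to be $1$. We write $\sigma_a$ for the action of $a \in \Gamma$, and we put $\Gamma_n = 1 + p^n\Zp$ and $\Lambda = E \otimes \Zp[[\Gamma]]$. The letter $\eta$ always denotes a character of $\Gamma$ of finite order. If its conductor is $p^n > 1$, we set $\tau(\eta^{-1}) = \sum_{a \in \Gamma/\Gamma_n} \eta(a)^{-1}\zeta_n^a$.

Let $X$ be the open disc $v(q-1) > 0$ over $E$. For $u \in X(\Cp)$ put $s(u) = v(u-1)$. We shall often use the inequality
\begin{equation}
 \label{eq:power}
 s(u^p) \ge \min\big(p\,s(u),\ s(u) + 1\big).
\end{equation}
For rational $0 < r \le 1$, let $X_r$ be the annulus $0 < s \le r$. The $p$-th power map $X_{r/p} \to X_r$ is a $\mu_p$-torsor which multiplies $s$ by $p$. The Robba ring $\cR = \bigcup_r \cO(X_r)$ contains $t = \log q$, and carries the operators $\vp(q) = q^p$, $\sigma_a(q) = q^a$ and $\partial = q\frac{d}{dq}$.

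Let $\cW$ be the space of characters of $\Gamma$, over $E$. For $a \in \Gamma$ let $[a]$ be the function $\kappa \mapsto \kappa(a)$. For $m \ge \nu$ define
\[ w_m : \cW \to X, \qquad w_m(\kappa) = \kappa(\exp p^m), \]
and put $w = w_\nu$. Then $w_m = w^{p^{m-\nu}}$, and $w$ maps each component of $\cW$ isomorphically onto $X$. We put $\cW_r = w^{-1}(X_r)$ and $\cR(\Gamma) = \bigcup_r \cO(\cW_r)$. As an $\cR$-module via $w_m$, the ring $\cR(\Gamma)$ is free on the elements $[a]$, where $a$ runs over representatives of $\Gamma/\Gamma_m$. Finally, for $j \in \ZZ$ we put $\ell_j = p^{-\nu}\log w - j$. Its zeros are simple, and they are the characters $\eta\chi^j$.

\subsection{The differential equation of a de Rham representation}

Let $V$ be an $E$-linear de Rham representation of $G_{\Qp}$, with Hodge--Tate weights $h_1, \dots, h_d \ge 0$. The condition on the weights can always be achieved by a Tate twist. Let $\Ddag(V) \subset \Drig(V)$ be its $(\vp,\Gamma)$-modules over the subring of bounded elements of $\cR$ and over $\cR$ respectively. We write $\psi$ for the usual left inverse of $\vp$, and $\nabla$ for the derivative of $a \mapsto \sigma_a$ at $a = 1$.

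\begin{theorem}[{Berger, \cite[\S 5]{Ber02}, \cite{Ber08}}]
 \label{thm:berger}
 There is a $(\vp,\Gamma)$-module $N$ of rank $d$ over $\cR$, with $\Drig(V) \subseteq N \subseteq \Drig(V)[1/t]$, which is stable under $\partial = t^{-1}\nabla$. For small $r$ it descends to a free $\cO(X_r)$-module $N_r$. Whenever $\zeta_n \in X_r$ there is a $\Gamma$-equivariant map
 \[ \iota_n : N_r \to \Qpn[[t]] \otimes_{\Qp} \DdR(V), \]
 semilinear over $q \mapsto \zeta_n \exp(t/p^n)$, whose linearization is an isomorphism; and $\iota_{n+1} \circ \vp = \iota_n$. An element $y \in N$ lies in $\Drig(V)$ if and only if, for all large $n$ and all $j \ge 0$, the coefficient of $t^j$ in $\iota_n(y)$ lies in $\Qpn \otimes \Fil^{-j}\DdR(V)$.
\end{theorem}

We regard $N_r$ as a vector bundle with connection on $X_r$, and write $N_u$ for its fibre at $u \in X_r(\Cp)$. The operators $\vp$ and $\sigma_a$ give isomorphisms
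\[ \vp : N_{u^p} \to N_u, \qquad \sigma_a : N_{u^a} \to N_u, \]
such that $(\vp y)(u) = \vp(y(u^p))$ and $(\sigma_a y)(u) = \sigma_a(y(u^a))$. They preserve local horizontal sections, since $\partial\vp = p\vp\partial$ and $\partial\sigma_a = a\sigma_a\partial$. We set
\[ D = \Cp \otimes_E \DdR(V), \qquad \cN(V) = w^*N = \cR(\Gamma) \otimes_{\cR, w} N. \]

\subsection{Iwasawa cohomology}

Let $\HIw(\Qp, V)$ be the Iwasawa cohomology of $V$ along $\Qpi/\Qp$. For a class $z$, let $z_{n,j}$ be the image of $z \otimes e_{-j}$ in $H^1(\Qpn, V(-j))$, and put
\[ \exp^*_{n,j}(z) = \exp^*(z_{n,j}) \otimes t^{-j}e_j \ \in\ \Qpn \otimes_{\Qp} \DdR(V), \]
where $\exp^*$ is the Bloch--Kato dual exponential. We use the same notation for its image in $D$.

\begin{theorem}[Fontaine, Cherbonnier--Colmez, Colmez]
 \label{thm:iwasawa}
 \mbox{~}
 \begin{enumerate}[(i)]
  \item There is a basis of $\Ddag(V)$ in which the entries of the matrix of $\vp$, and of its inverse, are overconvergent Laurent series in $q-1$ with coefficients in $\cO_E$.
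  \item There is a $\Lambda$-linear isomorphism $z \mapsto y_z$ from $\HIw(\Qp, V)$ to $\Ddag(V)^{\psi = 1}$. For all large $n$ and all $j$, the coefficient of $t^j$ in $\iota_n(y_z)$ is $p^n \exp^*_{n,j}(z)$.
  \item For any $(\vp,\Gamma)$-module $M$ over $\cR$, the element $w - 1 \in E[\Gamma]$ is invertible on $M^{\psi = 0}$, and the action of $E[\Gamma][(w-1)^{-1}]$ extends by continuity to $\cR(\Gamma)$. The map $z \mapsto (1 - \vp)y_z$ induces an isomorphism
  \[ \cR(\Gamma) \otimes_\Lambda \HIw(\Qp, V) \cong \Drig(V)^{\psi = 0}. \]
 \end{enumerate}
\end{theorem}

\begin{proof}
 See \cite{CC98} for (i), and \cite[\S\S II.1, III.3 and Th\'eor\`eme IV.2.1]{CC99} for (ii). For (iii) see \cite[\S V.1]{Col10b} or \cite[\S\S 3.1, 4.3, 4.4]{KPX}.
\end{proof}

\section{Construction of the Mellin transform}
\label{sect:mellin}

In this section we construct an isomorphism of $\cR(\Gamma)$-modules
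\[ \Mel : N^{\psi = 0} \xrightarrow{\ \cong\ } \cN(V). \]
For $N = \cR$ it should send $q^a$ to $[a]$. On the summand $q\vp^m(\cR)$ this is the map
\[ q\,\vp^m(q^x) \mapsto w_m^*\big(q^{\alpha(x)}\big), \qquad \alpha(x) = p^{-m}\log(1 + p^m x). \]
We shall write $q^x \mapsto q^{\alpha(x)}$ as a differential operator, and show that for large $m$ it converges on $N$.

\subsection{Horizontal sections}
\label{sect:horizontal}

Fix $r_0 \le 1$ such that $N_{r_0}$ is defined, and fix a basis of $N_{r_0}$. We define a norm $\|\cdot\|$ on each fibre $N_u$. If $r_0/p < s(u) \le r_0$, it is the supremum norm in the given basis. The other norms are determined by requiring that each map $\vp : N_{u^p} \to N_u$ be an isometry. For a section $y$ put
\[ \|y\|_s = \sup\{ \|y(u)\| : s(u) = s \}. \]
Over any closed subannulus the fibre norms are uniformly equivalent to those given by the basis, so they define the usual Fr\'echet topology of $N_r$. We call a section of $N$, or of $\cN(V)$, \emph{bounded} if the norms of its values are bounded near the boundary.

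The operators $\vp$, $\sigma_a$ and $\psi$ preserve bounded sections. For $\vp$ this is clear. For $\sigma_a$ it holds because $\sigma_a$ commutes with $\vp$ and is bounded over $r_0/p \le s \le r_0$. For $\psi$ it follows from the formula $(\psi y)(u) = p^{-1}\sum_{u_1^p = u} \vp^{-1}(y(u_1))$.

The first part of the next proposition is a form of Dwork's trick.

\begin{proposition}
 \label{prop:discs}
 There are integers $m_1 \ge 2$ and $B \ge p^{m_1}$ with the following properties. For $u \in X_{r_0}(\Cp)$, let $\fB(u)$ be the closed disc $v(q - u) \ge B s(u)$ over $\Cp$.
 \begin{enumerate}[(i)]
  \item Over $\fB(u)$, the bundle $N$ has a basis of horizontal sections which is orthonormal in every fibre.
  \item If $a \in \Gamma_{m_1}$ and $u^a \in \fB(u)$, then $\sigma_a$ fixes the horizontal sections over $\fB(u)$.
 \end{enumerate}
 Part (i) holds for any finite free $\cR$-module with a connection and a Frobenius structure.
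\end{proposition}

Note that $s$ is constant on $\fB(u)$, and that $q \mapsto q^a$ maps $\fB(u)$ onto $\fB(u^a)$.

\begin{proof}
 We first work over the affinoid $U = \{ r_0/p \le s \le r_0 \}$. Let $G_j$ be the matrix of $(d/dq)^j$ on the fixed basis. By the Leibniz rule there is a constant $C$ with $|G_j| \le C^j$ on $U$. Hence there is an integer $c \ge 2$ such that, for every $u \in U(\Cp)$, the series $\sum_j G_j(u)(q-u)^j/j!$ converges on the disc $\fB_0(u) = \{ v(q-u) \ge c\}$ and is congruent there to the identity modulo $p$. This series expresses the fixed basis in terms of a horizontal basis $(\epsilon_i)$ over $\fB_0(u)$. So $(\epsilon_i)$ is orthonormal in every fibre if $s(u) > r_0/p$.

 The operator norm of $\sigma_a - 1$ on the Banach space $N(U)$ tends to $0$ as $a \to 1$. So we can choose $m_1 \ge 2$ such that $\sigma_a = \exp(\log(a)\nabla)$ on $N(U)$ for $a \in \Gamma_{m_1}$. Since $\log$ is bounded on $U$, we may also assume that for all $u \in U(\Cp)$ the map
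 \[ x \mapsto u^{\exp x} = u \cdot \exp\big( (\exp x - 1)\log u\big) \]
 is analytic on the disc $v(x) \ge m_1$, with values in $\fB_0(u)$.

 Let $y \in N(U)$, and write $y = \sum y_i \epsilon_i$ over $\fB_0(u)$. Since $\nabla = t\partial$, we have $\nabla^l y = \sum (\nabla^l y_i)\epsilon_i$. Moreover $\sum_l (\nabla^l y_i)(u)x^l/l!$ is the Taylor series of $y_i(u^{\exp x})$. Hence
 \[ \sigma_a(y(u^a)) = (\sigma_a y)(u) = \sum_i y_i(u^a)\,\epsilon_i(u) \qquad (a \in \Gamma_{m_1}). \]
 The vectors $y(u^a)$ span $N_{u^a}$, so $\sigma_a(\epsilon_i(u^a)) = \epsilon_i(u)$. Thus the horizontal sections $\sigma_a\epsilon_i$ and $\epsilon_i$ agree at $u$, and are therefore equal.

 Now take $B \ge \max(p^{m_1}, p^{c+1}/r_0)$. Let $u \in X_{r_0}(\Cp)$ be arbitrary, and let $n \ge 0$ satisfy $r_0/p < p^n s(u) \le r_0$. For $q \in \fB(u)$ we have $s(q/u) \ge p^{c-n}$. We claim that $s((q/u)^{p^n}) \ge c$. If $n \ge c$, then by \eqref{eq:power} the first $n - c$ applications of the $p$-th power map bring $s$ to at least $1$, and each of the remaining $c$ adds at least $1$. If $n < c$, we start from $s \ge c - n \ge 1$, and each of the $n$ applications adds at least $1$.

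 So $q \mapsto q^{p^n}$ maps $\fB(u)$ into $\fB_0(u^{p^n})$. Applying $\vp^n$ to the horizontal basis over the latter disc gives a horizontal basis over $\fB(u)$. It is orthonormal by the definition of the norms, and it satisfies (ii) because $\sigma_a$ commutes with $\vp$. The action of $\Gamma$ was not used for (i).
\end{proof}

From now on we fix an integer $m \ge m_1$ with $p^{m-2} \ge B + 1$, and we consider only radii $r \le \min(r_0, p^{-m})$. Then $Br < 1$, and \eqref{eq:power} gives
\begin{equation}
 \label{eq:orbit}
 u^a \in \fB(u) \qquad \text{for all } u \in X_r(\Cp) \text{ and } a \in \Gamma_m .
\end{equation}

\subsection{A differential operator of infinite order}

Let $\alpha(x) = p^{-m}\log(1 + p^m x)$, as above. Define $M_j \in \Zp[[q-1]]$ by the Mahler expansion
\begin{equation}
 \label{eq:mahler}
 q^{\alpha(x) - x} = \sum_{j \ge 0} M_j(q)\binom{x}{j} \qquad (x \in \ZZ_{\ge 0}).
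\end{equation}
In particular $M_0 = 1$.

\begin{lemma}
 \label{lem:mahler}
 For $u \in X_r(\Cp)$ and $j \ge 0$ we have $v(M_j(u)) \ge j\, p^{m-2} s(u)$.
\end{lemma}

The proof is elementary, and is given in appendix \ref{app:mahler}.

By Lemma \ref{lem:mahler} and Cauchy's inequality on $\fB(u)$, the $j$-th term of the series
\[ \lambda_u(\phi) = \sum_{j \ge 0} M_j(u)\, u^j\, \frac{\phi^{(j)}(u)}{j!} \qquad \big(\phi \in \cO(\fB(u))\big) \]
has absolute value at most $p^{-j s(u)}\sup|\phi|$. So $\lambda_u$ is a continuous linear form on $\cO(\fB(u))$. It satisfies
\begin{equation}
 \label{eq:lambda}
 \lambda_u(q^x) = u^{\alpha(x)} \qquad (x \in \Zp);
\end{equation}
this is \eqref{eq:mahler} for $x \in \ZZ_{\ge 0}$, and the general case follows by continuity. Since polynomials are dense in $\cO(\fB(u))$, equation \eqref{eq:lambda} characterizes $\lambda_u$.

\begin{proposition}
 \label{prop:A}
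 The series $A = \sum_{j \ge 0} M_j \binom{\partial}{j}$ converges to a continuous $E$-linear automorphism of $N_r$, which preserves each norm $\|\cdot\|_s$. Moreover:
 \begin{enumerate}[(i)]
  \item if $y = \sum y_i\epsilon_i$ over $\fB(u)$, with the $\epsilon_i$ horizontal, then $(Ay)(u) = \sum \lambda_u(y_i)\,\epsilon_i(u)$;
  \item if $a = 1 + p^m b \in \Gamma_m$, then $A(q^b\sigma_a y) = q^{\alpha(b)} A(y)$.
 \end{enumerate}
\end{proposition}

\begin{proof}
 We have $\binom{\partial}{j} = \frac{q^j}{j!}\big(\frac{d}{dq}\big)^j$. So in a horizontal basis over $\fB(u)$, the value at $u$ of the $j$-th term of $Ay$ is obtained by applying the $j$-th term of $\lambda_u$ to the coordinates $y_i$. If the basis is orthonormal in every fibre, then $\sup|y_i| \le \|y\|_{s(u)}$. Hence
 \[ \Big\| M_j \binom{\partial}{j} y \Big\|_s \le p^{-js}\, \|y\|_s . \]
 Thus the series converges uniformly on closed subannuli, (i) holds, and $\|(A - 1)y\|_s \le p^{-s}\|y\|_s$. It follows that $A$ preserves the norms, and that $\sum_{l \ge 0} (1 - A)^l$ converges to an inverse of $A$.

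 For (ii), Proposition \ref{prop:discs}(ii) and \eqref{eq:orbit} show that $q^b\sigma_a y = \sum q^b y_i(q^a)\epsilon_i$ over $\fB(u)$. So by (i) we must prove that
 \[ \lambda_u\big(q^b\phi(q^a)\big) = u^{\alpha(b)}\lambda_u(\phi) \]
 for $\phi \in \cO(\fB(u))$. It suffices to take $\phi = q^x$. Since $1 + p^m(b + ax) = a(1 + p^m x)$, we have $\alpha(b + ax) = \alpha(b) + \alpha(x)$, and the claim follows from \eqref{eq:lambda}.
\end{proof}

\begin{remark}
 On Amice transforms of distributions, $A$ is the direct image under $\alpha : \Zp \to \Zp$. Colmez \cite{Col10a} has defined such direct images on \'etale $(\vp,\Gamma)$-modules, as limits of Riemann sums. Here the connection allows us to define the direct image over the Robba ring, and to see that it is a local operator.
\end{remark}

\subsection{Definition of the Mellin transform}

Let $S$ be a set of representatives of $\Gamma/\Gamma_m$. Since $N = \bigoplus_{i \bmod p^m} q^i\vp^m(N)$, every $y \in N^{\psi = 0}$ can be written uniquely as
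\[ y = \sum_{a \in S} \sigma_a\big(q\,\vp^m(y_a)\big), \qquad \text{with } y_a = \psi^m(q^{-1}\sigma_a^{-1}y) \in N. \]
For $y \in N$ write $w_m^* y = w^*(\vp^{m-\nu}y) \in \cN(V)$. Since $\vp^*N = N$, this identifies $\cN(V)$ with $\cR(\Gamma) \otimes_{\cR, w_m} N$. Hence $\cN(V) = \bigoplus_{a \in S} [a] \cdot \{ w_m^* y : y \in N\}$.

\begin{definition}
 For $y \in N^{\psi = 0}$ we put $\Mel(y) = \sum_{a \in S}\, [a] \cdot w_m^*(A y_a)$.
\end{definition}

\begin{theorem}
 \label{thm:mellin}
 The map $\Mel : N^{\psi = 0} \to \cN(V)$ is an isomorphism of $\cR(\Gamma)$-modules. It takes bounded sections to bounded sections.
\end{theorem}

\begin{proof}
 It is a continuous bijection, by the two decompositions above and Proposition \ref{prop:A}. Let $a = 1 + p^m b \in \Gamma_m$. Then $\sigma_a(q\vp^m y) = q\vp^m(q^b\sigma_a y)$, and $w_m^*(q^{\alpha(b)}) = [a]$. So Proposition \ref{prop:A}(ii) shows that $\Mel$ does not depend on $S$, and hence that it is $\Gamma$-equivariant. It is then $\cR(\Gamma)$-linear by continuity. If $y$ is bounded, so are the $y_a$, and hence so are the $Ay_a$ and $\Mel(y)$.
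\end{proof}

\section{Evaluation at characters}
\label{sect:evaluation}

\subsection{The de Rham trivialization}

Let $\xi \in X_r(\Cp)$ be a root of unity of order $p^n$. Composing $\iota_n$ with the map $\zeta_n \mapsto \xi$ identifies the completed stalk of $N$ at $\xi$ with $\Cp[[t]] \otimes D$, and $\partial$ becomes $p^n\, d/dt$. This identifies the space of horizontal sections over $\fB(\xi)$ with $D$.

The identification depends only on the disc. Indeed, since $B \ge p^{m_1}$, any other root of unity in $\fB(\xi)$ has the form $\xi^a$ with $a \in \Gamma_{m_1}$. As $\iota_n$ is $\Gamma$-equivariant, the identifications given by $\xi$ and $\xi^a$ differ by the action of $\sigma_a$, which is trivial by Proposition \ref{prop:discs}(ii).

Over the union of the discs $\fB(\xi)$ we may therefore regard sections of $N$ as $D$-valued analytic functions. In these terms $\partial = q\frac{d}{dq}$, and Theorem \ref{thm:berger} gives
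\begin{equation}
 \label{eq:dR}
 (\sigma_a y)(q) = y(q^a), \qquad (\vp y)(q) = y(q^p).
\end{equation}

Let $\kappa = \eta\chi^j$, with $\eta$ of large conductor $p^n$. Then $w_m(\eta)$ is a root of unity of order $p^{n-m}$, and $w_m(\kappa) = w_m(\eta)\exp(jp^m)$ lies in $\fB(w_m(\eta))$ because $Br < 1$. In the same way $w(\kappa) \in \fB(w(\eta))$. So the value at $\kappa$ of a section of $\cN(V)$ is an element of $D$, and $(w_m^*y)(\kappa) = y(w_m(\kappa))$.

\subsection{A stationary phase formula}

\begin{theorem}
 \label{thm:evaluation}
 Let $y \in N^{\psi = 0}$. For every $\eta$ of sufficiently large conductor $p^n$, and every $j \ge 0$, we have
 \[ \Mel(y)(\eta\chi^j) = \frac{1}{\tau(\eta^{-1})} \sum_{a \in \Gamma/\Gamma_n} \eta(a)^{-1}\, (\partial^j y)(\zeta_n^a). \]
\end{theorem}

The sums on the right are those studied in \cite{RJ}. The proof uses the classical fact that a Gauss sum of large conductor is concentrated on a single coset.

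\begin{proof}
 Put $\kappa = \eta\chi^j$. Replacing $y$ by $\sigma_b y$ multiplies both sides by $\kappa(b)$. So we may assume that $y = q\vp^m(y_1)$ with $y_1 \in N_r$. We take $n \ge 2m+1$ large enough that $\zeta_{n-m} \in X_r$. Write $w_m(\eta) = \zeta_{n-m}^{c_0}$ with $c_0 \in \Gamma$, and put $u = w_m(\kappa)$, so that $\fB(u) = \fB(\zeta_{n-m}^{c_0})$. By Proposition \ref{prop:A}(i), the left-hand side is $\lambda_u(y_1)$.

 For $c \in \Gamma/\Gamma_m$ define a linear form on $\cO(\fB(\zeta_{n-m}^c))$ by
 \[ \mu_c(\phi) = \sum_{a \in c\Gamma_m/\Gamma_n} \eta(a)^{-1}\, \partial^j\big(q\,\phi(q^{p^m})\big)\Big|_{q = \zeta_n^a}. \]
 It is a finite linear combination of derivatives of $\phi$ at the points $\zeta_{n-m}^a$, which lie in the disc by \eqref{eq:orbit}. So it is well defined and continuous. By \eqref{eq:dR}, the right-hand side of the theorem is $\tau(\eta^{-1})^{-1}\sum_c \mu_c(y_1)$.

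 Let $x \in \ZZ_{\ge 0}$ and $b = 1 + p^m x = \exp(p^m\alpha(x))$. Then
 \[ \mu_c(q^x) = b^j \sum_{a \in c\Gamma_m/\Gamma_n} \eta(a)^{-1}\zeta_n^{ab} = \kappa(b)\,\tau_c = u^{\alpha(x)}\,\tau_c, \qquad \text{where } \tau_c = \sum_{a \in c\Gamma_m/\Gamma_n} \eta(a)^{-1}\zeta_n^a . \]
 The element $\gamma = \exp(p^{n-m})$ of $\Gamma_m$ satisfies $\gamma \equiv 1 + p^{n-m} \bmod p^n$ and $\eta(\gamma) = \zeta_m^{c_0}$. Substituting $a\gamma$ for $a$ therefore gives $\tau_c = \zeta_m^{c - c_0}\tau_c$. So $\tau_c = 0$ unless $c \equiv c_0 \bmod p^m$, and consequently $\tau_{c_0} = \tau(\eta^{-1})$.

 By the density of polynomials, $\mu_c = 0$ for $c \not\equiv c_0$. By \eqref{eq:lambda}, $\mu_{c_0} = \tau(\eta^{-1})\lambda_u$. This proves the theorem.
\end{proof}

\begin{remark}
 \label{rem:unique}
 For fixed $\eta$, infinitely many of the characters $\eta\chi^j$ with $j \ge 0$ lie in one closed disc around $\eta$. So a section of $\cN(V)$ is determined by its values at these characters, as $\eta$ runs over the characters of large conductor. In particular $\Mel$ does not depend on the choice of $m$.
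\end{remark}

\section{The regulator map}
\label{sect:regulator}

\subsection{Definition and values}

\begin{definition}
 The regulator of $V$ is the map
 \[ \cL_V : \HIw(\Qp, V) \to \cN(V), \qquad \cL_V(z) = \Mel\big((1 - \vp)y_z\big). \]
\end{definition}

\begin{theorem}
 \label{thm:regulator}
 Let $V$ be any de Rham representation of $G_{\Qp}$ with non-negative Hodge--Tate weights. The map $\cL_V$ is $\Lambda$-linear, and its values are bounded sections. For each $z$, the section $\cL_V(z)$ is characterized by the formula
 \begin{equation}
  \label{eq:interpolation}
  \cL_V(z)(\eta\chi^j) = \frac{j!\,p^{n(j+1)}}{\tau(\eta^{-1})} \sum_{a \in \Gamma/\Gamma_n} \eta(a)^{-1}\, \sigma_a\big(\exp^*_{n,j}(z)\big)
 \end{equation}
 for all $\eta$ of sufficiently large conductor $p^n$ and all $j \ge 0$.
\end{theorem}

\begin{proof}
 Linearity follows from Theorem \ref{thm:mellin}, and uniqueness from Remark \ref{rem:unique}. We apply Theorem \ref{thm:evaluation} to $(1 - \vp)y_z$. The quantity $(\partial^j\vp y_z)(\zeta_n^a) = p^j(\partial^j y_z)(\zeta_{n-1}^a)$ depends only on $a \bmod p^{n-1}$, so it contributes nothing to the sum. Since $\iota_n \circ \partial = p^n\frac{d}{dt} \circ \iota_n$, Theorem \ref{thm:iwasawa}(ii) gives
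 \[ (\partial^j y_z)(\zeta_n^a) = j!\, p^{n(j+1)}\,\sigma_a(\exp^*_{n,j}(z)). \]
 This proves \eqref{eq:interpolation}.

 For boundedness it suffices, by Theorem \ref{thm:mellin}, to show that the basis $(d_i)$ of $\Ddag(V)$ from Theorem \ref{thm:iwasawa}(i) consists of bounded sections of $N$. Suppose $\sum_l c_l(q-1)^l$ converges on $X_r$ and has integral coefficients. Then $v(c_l) + lr \ge -Cr$ for some constant $C \ge 0$. For $s \le r$ it follows that
 \[ v(c_l) + ls \ge \tfrac{s}{r}\big(v(c_l) + lr\big) \ge -Cs. \]
 Applying this to the inverse of the matrix of $\vp$, we find that
 \[ \max_i \|d_i(u)\| \le p^{Cs(u)} \max_i \|d_i(u^p)\| \]
 whenever $s(u)$ is small. We iterate this until we reach a fixed closed annulus. The exponents form a geometric progression with bounded largest term, so their sum is bounded.
\end{proof}

\begin{remark}
 \label{rem:RJ}
 The right-hand side of \eqref{eq:interpolation} is the quantity which is interpolated on a disc around $\eta$ in \cite{RJ}, where the local statement is normalized with $\eta^{-1}$ in place of $\eta$. So the function of \cite{RJ} agrees with $\cL_V(z)$ near each $\eta$ of large conductor, and $\cL_V(z)$ is its analytic continuation. In particular, the description in \cite{RJ} of the values at $j \ll 0$ by Bloch--Kato logarithms applies to $\cL_V(z)$.
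\end{remark}

\subsection{The image of the regulator}

Let $h = \max_i h_i$.

\begin{theorem}
 \label{thm:image}
 The regulator induces an injection $\cR(\Gamma) \otimes_\Lambda \HIw(\Qp, V) \to \cN(V)$ of free $\cR(\Gamma)$-modules of rank $d$. Its image consists of the sections $F$ such that
 \[ F(\eta\chi^j) \in \Fil^{-j} D \]
 for $0 \le j < h$ and all $\eta$ of sufficiently large conductor. Its determinant is $\prod_{i=1}^d \ell_0\ell_1\cdots\ell_{h_i - 1}$, up to a unit of $\cR(\Gamma)$.
\end{theorem}

\begin{proof}
 By Theorems \ref{thm:iwasawa}(iii) and \ref{thm:mellin}, the map is injective with image $\Mel(\Drig(V)^{\psi = 0})$. Let $y \in N^{\psi = 0}$. By Theorem \ref{thm:berger}, $y$ lies in $\Drig(V)$ if and only if, for all large $n$ and $0 \le j < h$, the function $a \mapsto (\partial^j y)(\zeta_n^a)$ on $\Gamma/\Gamma_n$ takes values in $\Fil^{-j}D$. Since $\psi(\partial^j y) = 0$, this function has sum zero on each coset of $\Gamma_{n-1}$. So its Fourier expansion involves only characters $\eta$ of conductor $p^n$. By Theorem \ref{thm:evaluation}, the coefficient of $\eta$ is a non-zero multiple of $\Mel(y)(\eta\chi^j)$. This gives the description of the image.

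 These conditions define a subsheaf of $w^*N$ on $\cW_r$, for small $r$. It is a vector bundle of rank $d$ on a finite union of annuli over $E$, hence free by \cite{Laz}. The quotient is supported at the points $\eta\chi^j$ with $0 \le j < h$, where it has length
 \[ \dim D/\Fil^{-j}D = \#\{ i : h_i > j\}. \]
 So the determinant has the same divisor as $\prod_i \ell_0\cdots\ell_{h_i-1}$.
\end{proof}

\begin{remark}
 The last assertion is the analogue of Perrin-Riou's formula $\delta(V)$ \cite{PR}. On the side of $(\vp,\Gamma)$-modules it corresponds to Nakamura's theorem $\delta(D)$ \cite{Nak}.
\end{remark}

\subsection{A cover of weight space}
\label{sect:cover}

Suppose now that $V$ is potentially crystalline. Let $K/\Qp$ be a finite Galois extension over which $V$ is crystalline, and let $K_0$ be its maximal unramified subfield, with Frobenius $\sigma$. Enlarging $K$, we may assume that $K_\infty = K\Qpi$ is totally ramified over $K_0$. Put
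\[ H = \Gal(K_\infty/\Qpi), \qquad I = \Gal(K_\infty/K_0\Qpi). \]
Thus $I$ is the image of $\Gal(\overline{\QQ}_p/\Qp^{\mathrm{ab}})$ in $H$.

Let $\DK(V)$ be the crystalline module of $V|_{G_K}$. Since $K \otimes_{K_0} \DK(V) = K \otimes_{\Qp} \DdR(V)$, we have $D = \Cp \otimes_{K_0 \otimes E} \DK(V)$. We say that $g \in W_{\Qp}$ has degree $n$ if it acts on $\overline{\mathbf{F}}_p$ by $x \mapsto x^{p^n}$. Following Fontaine, we let $W_{\Qp}$ act linearly on $D$ by
\[ \rho(g) = g \circ \vp^{-\deg g}. \]
The finite group $\rho(I)$ is the commutator subgroup of $\rho(W_{\Qp})$.

\begin{theorem}[{\cite[\S I.2, \S II.2 and Th\'eor\`eme C]{Ber08}}]
 \label{thm:bergerK}
 \mbox{~}
 \begin{enumerate}[(i)]
  \item The Robba ring $\BK$ of $K$ is the union of the rings of functions on annuli $X_{K,r}$ over $K_0$. For small $r$, the annulus $X_{K,r}$ is a finite \'etale Galois cover, with group $H$, of the annulus $0 < s \le r$ over $\Qp$.
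  \item For $\zeta_n \in X_r$, the constant term of $\iota_n$ is an $H$-equivariant surjection $\theta_n : \cO(X_{K,r}) \to K(\zeta_n)$. It acts as $\sigma^{-n}$ on $K_0$, and its kernel is generated by the $p^n$-th cyclotomic polynomial in $q$.
  \item We have $N = (\BK \otimes_{K_0} \DK(V))^H$, compatibly with $\vp$. The elements of $\DK(V)$ are horizontal, and $\iota_n(\phi \otimes x) = \iota_n(\phi)\,\vp^{-n}(x)$.
 \end{enumerate}
\end{theorem}

\begin{definition}
 Let $Y_r = X_{K,r} \otimes_{K_0, \sigma^\nu} \Cp$, and let $\cW_r^K = \cW_r \times_{X_r} Y_r$.
\end{definition}

Thus $\cW_r^K$ is a finite \'etale Galois cover of $\cW_r \otimes \Cp$ with group $I$, and it consists of one annulus above each component of $\cW_r$. The map $\phi \otimes x \mapsto \phi \cdot \vp^\nu(x)$ is a horizontal isomorphism from the pullback of $N$ to $Y_r$ onto $\cO_{Y_r} \otimes D$. So a section $F$ of $\cN(V)$ gives, for small $r$, an analytic function
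\[ \widetilde F : \cW_r^K \to D. \]
By Theorem \ref{thm:bergerK}(iii) it satisfies
\begin{equation}
 \label{eq:equivariance}
 \widetilde F(P\gamma) = \rho(\gamma)^{-1}\widetilde F(P) \qquad (\gamma \in I).
\end{equation}

We next describe the points above locally algebraic characters. For $\eta$ of large conductor $p^n$, let
\[ G(\eta) = \{ g \in W_{\Qp} : \deg g = n,\ g(\zeta_{n-\nu}) = w(\eta) \}. \]
For $g \in G(\eta)$, the homomorphism $g \circ \theta_{n-\nu}$ acts as $\sigma^\nu$ on $K_0$. So it defines a point of $Y_r$ above $w(\eta)$, and hence a point $(\eta, g)$ of $\cW_r^K$ above $\eta$. Every point above $\eta$ has this form, by Theorem \ref{thm:bergerK}(ii) and the fact that $K(\zeta_{n-\nu})/K_0$ is totally ramified.

We apply Proposition \ref{prop:discs}(i) to the $\cR$-module $E \otimes \BK$. It shows that, for large $n$, the algebra of the cover $Y_r$ over the disc $v(q - w(\eta)) \ge 1$ is spanned by locally constant functions. So the cover splits over this disc, which contains $w(\eta\chi^j)$ for all $j \in \ZZ$. We write $(\eta\chi^j, g)$ for the point of $\cW_r^K$ above $\eta\chi^j$ whose image in $Y_r$ lies on the same sheet as that of $(\eta, g)$. Every point above $\eta\chi^j$ has this form.

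\begin{proposition}
 \label{prop:covervalues}
 Let $F \in \cN(V)$. For $\eta$ of large conductor, $g \in G(\eta)$ and $j \in \ZZ$, we have
 \[ \widetilde F(\eta\chi^j, g) = \rho(g)^{-1} F(\eta\chi^j). \]
\end{proposition}

\begin{proof}
 Both trivializations of $N$ are horizontal, so on a given sheet they differ by a constant matrix. Hence we may take $j = 0$, and $F = w^*y$ with $y = \sum \phi_i \otimes x_i \in N$. The value $y(w(\eta)) \in D$ is obtained by applying $g \otimes 1$ to the constant term of $\iota_{n-\nu}(y)$. The operator $g \otimes 1$ on $K_\infty \otimes_{\Qp} \DdR(V)$ corresponds to $g \otimes g$ on $K_\infty \otimes_{K_0} \DK(V)$. Therefore
 \[ F(\eta) = \sum_i g\theta_{n-\nu}(\phi_i) \cdot g\vp^{\nu-n}(x_i) = \rho(g)\Big(\sum_i g\theta_{n-\nu}(\phi_i) \cdot \vp^\nu(x_i)\Big) = \rho(g)\widetilde F(\eta, g). \qedhere \]
\end{proof}

We say that an analytic function on $\cW_r^K$ has \emph{order} $\beta \ge 0$ if its supremum over the points above the circle $s \circ w = s$ is $O(s^{-\beta})$ as $s \to 0$. For $K = \Qp$ this is the usual condition $O(\log^\beta)$.

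\begin{proposition}
 \label{prop:growth}
 Suppose that the operator $\vp^n$ on $\DK(V)$ has norm $O(p^{n\beta})$ as $n \to \infty$. If $F \in \cN(V)$ is bounded, then $\widetilde F$ has order $\beta$.
\end{proposition}

\begin{proof}
 Let $P$ be a $\Cp$-point of $X_{K,r}$ above $u$, inducing any embedding of $K_0$. It identifies $N_u$ with $\Cp \otimes_{K_0 \otimes E, P} \DK(V)$, so a fixed lattice in $\DK(V)$ defines a norm $|\cdot|_P$ on $N_u$. Over the affinoid $r/p \le s \le r$, these norms are uniformly equivalent to $\|\cdot\|$.

 For general $u$, choose $n$ such that $u^{p^n}$ lies in this affinoid; then $p^n \le r/s(u)$. Under the identifications given by $P \circ \vp^n$ and $P$, the isometry $\vp^n : N_{u^{p^n}} \to N_u$ is $1 \otimes \vp^n$. Hence $|\cdot|_P \le C s(u)^{-\beta}\|\cdot\|$ on $N_u$, with $C$ independent of $P$. For $P \in Y_r$ the norm $|\cdot|_P$ is uniformly equivalent to a fixed norm on $D$, and the result follows.
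\end{proof}

\begin{remark}
 \mbox{~}
 \begin{enumerate}[(i)]
  \item If $V$ is crystalline we may take $K = \Qp$. Then $\rho(g)^{-1} = \vp^n$ for $g \in G(\eta)$, and Proposition \ref{prop:covervalues} turns \eqref{eq:interpolation} into the usual interpolation formula for Perrin-Riou's regulator.
  \item If $V$ is only potentially semistable, then \cite[Th\'eor\`eme C]{Ber08} describes $N$ in the same way after adjoining $\log(q-1)$. In that case $\cL_V(z)$ is a polynomial in $\log(w - 1)$ whose coefficients are vector-valued analytic functions on $\cW_r^K$.
 \end{enumerate}
\end{remark}

\section{Modular forms}
\label{sect:forms}

\subsection{Setup}

Fix embeddings of $\overline{\QQ}$ into $\mathbf{C}$ and $\Cp$, with $\zeta_n$ corresponding to $e^{2\pi i/p^n}$. Let $f = \sum a_l e^{2\pi i l z}$ be a newform of weight $k \ge 2$, of any level and character, with coefficients in $E$. Put $L(f, \eta, s) = \sum_{p \nmid l} a_l\eta(l)l^{-s}$.

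Let $f^*$ be the conjugate form, and let $V$ be the restriction to $G_{\Qp}$ of the representation $V_E(f^*)(k-1)$ of \cite{Kato}. It is de Rham with Hodge--Tate weights $0$ and $k-1$, and $f^*$ defines a basis $\omega$ of $\Fil^0\DdR(V)$.

\begin{theorem}[{Kato, \cite[Theorem 12.5]{Kato}}]
 \label{thm:kato}
 There are a class $z_f \in \HIw(\Qp, V)$ and periods $\Omega^\pm \in \mathbf{C}^\times$ such that, for $\eta$ of conductor $p^n > 1$ and $0 \le j \le k-2$,
 \[ \sum_{a \in \Gamma/\Gamma_n} \eta(a)^{-1}\sigma_a\big(\exp^*_{n,j}(z_f)\big) = \frac{L(f, \eta^{-1}, j+1)}{(2\pi i)^{j+1}\,\Omega^\pm} \cdot \omega, \qquad \pm = (-1)^j\eta(-1). \]
\end{theorem}

Some references have $-2\pi i$ in place of $2\pi i$ in formulae of this kind; the choice has no effect on the arguments below.

We assume from now on that the local component of $f$ at $p$ is supercuspidal. By Saito's theorem \cite{Saito}, $V$ is then potentially crystalline and $\rho$ is irreducible. We fix $K$ as in \S\ref{sect:cover}.

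\begin{definition}
 The $p$-adic $L$-function of $f$ is the analytic function $L_p(f) = \widetilde{\cL_V(z_f)} : \cW_r^K \to D$, defined for all small $r$.
\end{definition}

\subsection{Interpolation and uniqueness}

\begin{theorem}
 \label{thm:main}
 Let $f$ be a newform of weight $k \ge 2$ which is supercuspidal at $p$.
 \begin{enumerate}[(i)]
  \item For $\eta$ of sufficiently large conductor $p^n$, $0 \le j \le k-2$ and $g \in G(\eta)$, we have
  \[ L_p(f)(\eta\chi^j, g) = \frac{j!\, p^{n(j+1)}}{\tau(\eta^{-1})} \cdot \frac{L(f, \eta^{-1}, j+1)}{(2\pi i)^{j+1}\,\Omega^{\pm}} \cdot \rho(g)^{-1}\omega, \qquad \pm = (-1)^j\eta(-1). \]
  \item The function $L_p(f)$ has order $(k-1)/2$.
  \item It is the only analytic function $\cW_r^K \to D$ of order less than $k-1$ which satisfies (i).
 \end{enumerate}
\end{theorem}

\begin{proof}
 Part (i) follows from Theorem \ref{thm:regulator}, Proposition \ref{prop:covervalues} and Theorem \ref{thm:kato}.

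 For (ii), let $n_0 = [K_0 : \Qp]$. The operator $\vp^{n_0}$ is linear and commutes with $\rho$, so it acts on $D$ by a scalar. The space $\Cp \otimes_E \DK(V)$ is the direct sum of $D$ and its translates under $\vp$, so $\vp^{n_0}$ acts on all of it by the same scalar. By weak admissibility this scalar has valuation $-n_0(k-1)/2$. Hence $\vp^n$ has norm $O(p^{n(k-1)/2})$. Since $\cL_V(z_f)$ is bounded, Proposition \ref{prop:growth} gives (ii).

 For (iii) we adapt the argument of Amice--V\'elu and Vi\v{s}ik. Let $F$ be a coordinate of the difference of two such functions, of order $\beta < k-1$. It suffices to show that $F$ vanishes after shrinking $r$. The cover is \'etale, so for small $r$ the zeros of $\ell_0\cdots\ell_{k-2}$ on $\cW_r^K$ are simple, and they are among the points in (i). Thus $F = \ell_0\cdots\ell_{k-2}\cdot F_1$ with $F_1$ analytic.

 Let $s$ be small and not of the form $s(\zeta_n)$. Then $|\log q|$ is constant on the circle $s(q) = s$. It is at least $p^{-2}s^{-1}$, as one sees from the term $(q-1)^{p^n}/p^n$ with $1/p < p^n s \le 1$. So the supremum of $|F_1|$ above this circle is $O(s^{k-1-\beta})$, which tends to $0$ with $s$. On each component of $\cW_r$, the elementary symmetric functions of the conjugates of $F_1$ under $I$ are therefore Laurent series whose Gauss norms tend to $0$ along a sequence of radii tending to $1$. All the coefficients of such a series vanish. Hence $F_1 = 0$.
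\end{proof}

\subsection{Monodromy}

We now show that the cover cannot be avoided.

\begin{theorem}
 \label{thm:monodromy}
 Let $Z$ be any component of $\cW_r^K$. The values of $L_p(f)$ on $Z$ span $D$, and the stabilizer in $I$ of $L_p(f)|_Z$ is the kernel of $\rho|_I$. Thus the monodromy group of $L_p(f)$ on each boundary annulus is the commutator subgroup of $\rho(W_{\Qp})$.

 Moreover, for every non-zero linear form $\mu$ on $D$, the function $\mu \circ L_p(f)|_Z$ is non-zero and does not descend to $\cW_r$.
\end{theorem}

\begin{proof}
 Let $g \in W_{\Qp}$ have large degree $n$. Since $w$ is an isomorphism on each component of $\cW$, there is a character $\eta$ of conductor $p^n$ such that $g \in G(\eta)$ and $\eta\chi^{k-2}$ lies below $Z$. For large $n$ we have $L(f, \eta^{-1}, k-1) \ne 0$, by the theorems of Jacquet--Shalika if $k \ge 3$ and of Rohrlich if $k = 2$; see \cite[Theorem 13.5]{Kato}. So by Theorem \ref{thm:main}(i), the span of the values on $Z$ contains $\rho(g)^{-1}\omega$ for every $g$ of large degree.

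 An element of the Weil group of $K$ of degree $n_0$ acts on $D$ by the scalar $\vp^{-n_0}$. Hence the span contains $\rho(g)^{-1}\omega$ for all $g \in W_{\Qp}$, and it equals $D$ because $\rho$ is irreducible.

 By \eqref{eq:equivariance}, it follows that $\gamma \in I$ fixes $L_p(f)|_Z$ if and only if $\rho(\gamma) = 1$. In the same way, $\mu \circ L_p(f)|_Z$ is non-zero, and it is $I$-invariant only if $\mu$ is. The $I$-invariant linear forms make up a subrepresentation of the dual of $\rho$ on which $W_{\Qp}$ acts through an abelian quotient. Since $\rho$ is irreducible of dimension $2$, this subrepresentation is zero.
\end{proof}

\begin{corollary}
 \label{cor:nogo}
 Let $r$ be small, and let $\eta \in \cW_r$ have large conductor. There is no $D$-valued analytic function on the component of $\cW_r$ containing $\eta$ which agrees near $\eta$ with the function attached to $z_f$ in \cite{RJ}. In particular that function does not extend to $\cW$.
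\end{corollary}

\begin{proof}
 Suppose that $F$ is such a function, and let $g \in G(\eta)$. By Remark \ref{rem:RJ} and Proposition \ref{prop:covervalues}, the pullback of $\rho(g)^{-1}F$ agrees with $L_p(f)$ at infinitely many points $(\eta\chi^j, g)$ of a closed disc. So the two agree on the annulus $Z$ containing this disc. Then $L_p(f)|_Z$ is $I$-invariant, contradicting Theorem \ref{thm:monodromy}.
\end{proof}

\begin{remark}
 Let $f$ correspond to an elliptic curve with additive, potentially good reduction at $p \ge 5$. Suppose that inertia acts in $\rho$ through a cyclic group of order $e \in \{3, 4, 6\}$, with $e \mid p+1$. Frobenius acts on this group by inversion, so $\rho$ is irreducible and $\rho(I)$ is cyclic of order $e' = e/\gcd(e, 2)$. The corresponding cover is tame, and is obtained by adjoining an $e'$-th root of $T = w - 1$. In a suitably ordered basis of eigenvectors for inertia, we therefore have on each component
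 \[ L_p(f) = \big(T^{1/e'}L_1(T),\ T^{-1/e'}L_2(T)\big), \]
 where $L_1$ and $L_2$ are non-zero Laurent series of order $1/2$, convergent near $|T| = 1$.
\end{remark}

\appendix

\section{Proof of Lemma \ref{lem:mahler}}
\label{app:mahler}

The estimate is of the same kind as those used by Liu, Wan and Xiao \cite[\S 3]{LWX} in their study of the eigencurve near the boundary of weight space.

Fix $u \in X_r(\Cp)$ and put $\delta = p^{m-2}s(u)$, so that $\delta \le 1$. Let $\Delta$ be the forward difference operator. Let $\mathcal{A}$ be the set of functions $\phi : \ZZ_{\ge 0} \to \Cp$ such that
\[ v\big((\Delta^j\phi)(x)\big) \ge j\delta \qquad \text{for all } j, x \ge 0. \]
It is closed under sums and pointwise limits. It is also closed under products, by the Leibniz formula
\[ \Delta^j(\phi_1\phi_2)(x) = \sum_{i=0}^j \binom{j}{i}(\Delta^i\phi_1)(x)\,(\Delta^{j-i}\phi_2)(x+i). \]
Since $M_j(u)$ is the value at $x = 0$ of $\Delta^j(u^{\alpha(x) - x})$, it suffices to show that $u^{\alpha(x) - x}$ lies in $\mathcal{A}$.

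We have
\[ \alpha(x) - x = \sum_{i \ge 2} (-1)^{i-1}\frac{p^{m(i-1)}}{i}\,x^i . \]
As $v(i) \le i-1$, the coefficient of $x^i$ has valuation at least $(m-1)(i-1) \ge (m-2) + (i-1)$. Moreover $x^i$ is a $\ZZ$-linear combination of the $\binom{x}{l}$ with $1 \le l \le i$. Hence
\[ \alpha(x) - x = \sum_{l \ge 1} b_l\binom{x}{l}, \qquad v(b_l) \ge (m-2) + (l-1). \]

By \eqref{eq:power} we have $s(u^{p^{m-2}}) \ge \delta$. Since $\min(pl\delta,\ l\delta + 1) \ge (l+1)\delta$, induction on $l$ gives $s(u^{p^{m-2+l-1}}) \ge l\delta$. So $u_l = u^{b_l}$ satisfies $v(u_l - 1) \ge l\delta$. Now
\[ u^{\alpha(x) - x} = \prod_{l \ge 1} u_l^{\binom{x}{l}}, \qquad u_l^{\binom{x}{l}} = \sum_{i \ge 0} (u_l - 1)^i \binom{\binom{x}{l}}{i}, \]
and for each $x \in \ZZ_{\ge 0}$ the product and the sums are finite. The $i$-th term of the last sum is an integer-valued polynomial in $x$ of degree $li$, multiplied by a constant of valuation at least $li\delta$. It is killed by $\Delta^j$ for $j > li$, so it lies in $\mathcal{A}$. Hence $u^{\alpha(x) - x} \in \mathcal{A}$, as required. \qed

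\end{document}
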